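\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{mainthm}}
\newtheorem*{freecor}{Corollary~\ref{freecor}}
\newtheorem*{kahlercor}{Corollary~\ref{kahlercor}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fs}{{\mathcal F}}
\newcommand{\Xs}{{\mathcal X}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\poly}[1]{\langle #1 \rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
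\renewcommand{\preceq}{\preccurlyeq}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Kernels in products of hyperbolic groups]{The Dehn functions of kernels in products of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely presented subgroup of a product of three free groups has linear, quadratic, or quartic Dehn function. This follows from a computation for coabelian subgroups in products of hyperbolic groups, which is exact for three or four factors and gives the exponent for more.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_1,\dotsc,G_n$ be finitely presented groups, with $n\geq3$, and let $\phi\colon G_1\times\dotsm\times G_n\to\Z^r$ be a homomorphism whose restriction to each factor is surjective, with $r\geq1$. We call $\ker\phi$ a \emph{kernel of type $(n,r)$}. It maps onto every pair of factors, so it is finitely presented \cite{BHMS}. When all the factors are free of rank $m$, it is denoted $K^n_m(r)$.

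Kernels with free factors account for all finitely presented subgroups of a product of three free groups, up to finite index, apart from those which are products of free groups themselves. The same holds for subgroups of type $\Fs_{n-1}$ in a product of $n$ free groups. Here \emph{type $\Fs_l$} means that some classifying space has finite $l$--skeleton.

The problem of finding the Dehn functions of these kernels goes back to Dison \cite{Dison:thesis}. He obtained the upper bound $N^{2r+2}$, and a cubic lower bound for $K^3_2(2)$ \cite{Dison:cubic}. The groups $K^n_2(1)$ are the Stallings--Bieri groups, whose Dehn functions were shown to be quadratic by Dison, Elder, Riley, and Young \cite{DERY} for $n=3$ and by Carter and Forester \cite{CF} for all $n$. Kropholler and Llosa Isenrich \cite{KL} extended the method of \cite{CF} to further types, including $(4,2)$.

The best results to date are due to Ascari, Bertolotti, Italiano, Llosa Isenrich, and Migliorini \cite{ABILM1,ABILM2}. They proved that the Dehn function is quadratic when $r\leq n-2$, and that it is quartic for $K^3_2(2)$. For the other groups $K^n_r(r)$ they left the following gaps. When $n=3$ the Dehn function lies between $N^4$ and $N^9$ (or $N^8$ if $r=3$). When $n=4$ it lies between $N^2$ and $N^5$, and when $n\geq5$ it lies between $N^2$ and $N^4$. We close the first two gaps and find the exponent in the third, for arbitrary hyperbolic factors.

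\begin{mainthm}
Let $K$ be a kernel of type $(n,r)$ with hyperbolic factors.
\begin{enumerate}
\item If $n=3$ and $r\geq2$ then $\delta_K(N)\simeq N^4$.
\item If $n=4$ and $r\geq3$ then $\delta_K(N)\simeq N^3$.
\item In all other cases, $N^2\preceq\delta_K(N)\preceq N^{2+\epsilon}$ for every $\epsilon>0$.
\end{enumerate}
The upper bounds hold whenever the factors are combable.
\end{mainthm}

Our argument does not remove the $\epsilon$ in (3). This does not affect the following classification.

\begin{freecor}
Let $S$ be a subgroup of a product of $n\geq3$ free groups.
\begin{enumerate}
\item If $n=3$ and $S$ is finitely presented, then $\delta_S$ is linear, quadratic, or quartic.
\item If $n=4$ and $S$ is of type $\Fs_3$, then $\delta_S$ is linear, quadratic, or cubic.
\item If $S$ is of type $\Fs_l$ with $l\geq 2n/3$, then $\delta_S(N)\preceq N^4$.
\end{enumerate}
\end{freecor}

All the possibilities in (1) and (2) occur. It is asked in \cite[Section 1.3]{ABILM1} for which $n$ and $l$ the subgroups of type $\Fs_l$ have a common polynomial isoperimetric function, and a positive answer is given there for $l=n-1$. Part (3) gives a positive answer for all $l\geq 2n/3$.

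Taking the factors to be surface groups leads to a second application. Llosa Isenrich and Tessera \cite{LT} asked which functions are Dehn functions of K\"ahler groups. They noted linear, quadratic, and exponential examples, and found one more whose Dehn function lies between $N^3$ and $N^6$.

\begin{kahlercor}
There is a smooth complex projective surface whose fundamental group has Dehn function $\simeq N^4$.
\end{kahlercor}

\subsection*{Methods}
The plan for the upper bounds comes from Carter and Forester \cite{CF}. They regard the kernel as a level set, and let one factor move along a line to cancel the changes of height in the others. This produces many overlapping subspaces in which loops are easy to fill. They use these to fill triangles, and they assemble the triangles in a dyadic pattern due to Gromov \cite{Gromov} (see also \cite{Young}).

In type $(n,r)$ there may be too few factors to supply a line for each coordinate of $\Z^r$. We therefore use different subspaces, one for each \emph{real} linear subspace $V\subset\R^r$ of dimension at most $n-2$. The Slab Lemma (\ref{slab}) says that loops whose heights stay near $V$ have quadratic area, uniformly in $V$. We then push a disk from the ambient product into the level set, as in \cite{ABDDY,Dison:thesis,ABILM1}, but along Euclidean straight lines. A unit square is pushed into a slab of dimension one, a straight strip into a slab of dimension two, and a flat rectangle into a slab of dimension three. This is the source of the exponents $4$, $3$, and $2$.

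For $n\geq4$ this argument only handles loops with boundedly many straight sides. The dyadic pattern reduces a general loop to these, together with a controlled number of much shorter loops, and an induction finishes the proof. Inductions on subdivided loops go back to \cite{Gromov}; see also \cite{Papasoglu}.

The lower bounds come from invariant $2$--forms on nilpotent Lie groups, a classical tool \cite{BMS,Gromov,Pittet}. We map the kernel to such a group by a Lipschitz map which need not be a homomorphism. For free factors the quartic lower bound is already in \cite{ABILM2}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Dehn functions}
Fix a finite presentation of a group $G$. We identify words with edge paths in the Cayley graph, and call a word a \emph{loop} if it represents $1$. The \emph{area} of a loop is the least number of conjugates of relators and their inverses whose product is freely equal to it. The \emph{Dehn function} $\delta_G(N)$ is the largest area of a loop of length at most $N$. We write $f\preceq g$ if $f(N)\leq Cg(CN+C)+CN+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the Dehn function is a quasi-isometry invariant. It is linear for hyperbolic groups and at least quadratic for all others.

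\subsection*{Free factors}
Let $F$ be free with basis $a_1,\dotsc,a_r,b_1,\dotsc,b_{m-r}$. The \emph{height} $h\colon F\to\Z^r$ sends $a_i$ to the basis vector $e_i$ and $b_j$ to $0$. For $g=(g_1,\dotsc,g_n)\in F^n$ let $\phi(g)=\sum_\alpha h(g_\alpha)$, so that $K^n_m(r)=\ker\phi$. We write $u^{(\alpha)}$ for the copy of $u\in F$ in factor $\alpha$. Let $\Xs\subset K^n_m(r)$ consist of the elements
\[ x_i^{\alpha\beta}=a_i^{(\alpha)}\bigl(a_i^{(\beta)}\bigr)^{-1}\quad(\alpha\neq\beta)\qquad\text{and}\qquad b_j^{(\alpha)}. \]
A \emph{syllable} is a power of a basis element in one factor, and an \emph{$\Xs$--syllable} is a power of an element of $\Xs$. The \emph{size} of either is the absolute value of its exponent.

\begin{lemma}\label{undistorted}
Let $I$ be a set of at least three factors. Suppose $g\in K^n_m(r)$ is a product of $\ell$ syllables of size at most $\sigma$, all lying in factors from $I$. Then $g$ is a product of at most $(r+2)\ell$ $\Xs$--syllables of size at most $\sigma$, involving only factors from $I$.
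\end{lemma}

Taking $\sigma=1$, we see that $\Xs$ generates $K^n_m(r)$ and that this group is undistorted in $F^n$.

\begin{proof}
Fix $\alpha\in I$. Delete the syllables in factor $\alpha$, and replace each $a_i^{(\beta)}$ by $x_i^{\beta\alpha}$ in the rest. The resulting element differs from $g$ by some $u^{(\alpha)}$, where $h(u)=0$ and $u$ is a product of at most $\ell$ syllables of size at most $\sigma$.

Suppose that the only letters $a_i$ in this product have $i\leq j$. If $j=0$ then $u^{(\alpha)}$ is already in the required form. Otherwise choose distinct $\beta,\gamma\in I\setminus\{\alpha\}$. Replace $a_j^{(\alpha)}$ by $x_j^{\alpha\gamma}$, and $a_i^{(\alpha)}$ by $x_i^{\alpha\beta}$ for $i<j$. The exponent sum of $a_j$ is zero, so the new word represents $u^{(\alpha)}v^{(\beta)}$, where $v$ satisfies the same conditions as $u$ with $j-1$ in place of $j$. Now use induction on $j$.
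\end{proof}

We will use the following known result. The case $r=1$ is from \cite{CF}, the case $(4,2)$ is from \cite{KL}, and the general statement is from \cite{ABILM2}.

\begin{theorem}\label{known}
A kernel of type $(n,r)$ with free factors has quadratic Dehn function if $r\leq n-2$.
\end{theorem}

\subsection*{Combable factors}
We call a finitely generated group \emph{combable} if there are a constant $\kappa$ and edge paths $\gamma_g$ from $1$ to $g$, possibly with pauses, such that $\gamma_g(t)=g$ for $t\geq\kappa\abs{g}$ and $d(\gamma_g(t),\gamma_{g'}(t))\leq\kappa\,d(g,g')$ for all $t$. Hyperbolic groups are combable, and the property passes to direct products and to finite index subgroups.

Let $K$ be any kernel of type $(n,r)$. Each $G_\alpha$ is generated by $r$ elements mapping to $e_1,\dotsc,e_r$ and finitely many elements mapping to $0$. So for large $m$ there are height-preserving surjections $F\to G_\alpha$. They induce a surjection $\widetilde K=K^n_m(r)\to K$. We present $K$ by adding finitely many relators to a presentation of $\widetilde K$ on $\Xs$.

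\begin{lemma}\label{transfer}
If the factors of $K$ are combable and $\delta_{\widetilde K}(N)\preceq N^D$ with $D>2$, then $\delta_K(N)\preceq N^D$.
\end{lemma}

\begin{proof}
Let $k\leq N$ be positive integers; implied constants will depend on neither. A loop $w$ in $K$ of length at most $N$ represents some $(u_1,\dotsc,u_n)\in\widetilde K$, where $u_\alpha$ is a loop in $G_\alpha$ of length at most $N$. Mark $k$ nearly equally spaced vertices on $u_\alpha$, and mark their combing paths at the multiples of time $\lceil\kappa N/k\rceil$. Joining neighboring marks gives a $k\times k$ grid of mesh $O(N/k)$. Hence $u_\alpha$ is freely equal to a product of $k^2$ words $vcv^{-1}$, where $\abs{v}=O(N)$ and $c$ is a loop in $G_\alpha$ of length $O(N/k)$.

Each $c$ has height zero. By Lemma \ref{undistorted}, $c^{(\alpha)}$ is represented by a word in $\Xs$ of length $O(N/k)$, and this word is a loop in $K$. Each $v$ is the $\alpha$--coordinate of a word in $\Xs$ of length $\abs{v}$. So $w$ is equal in $\widetilde K$ to a word of length $O(k^2N)$ which is a product of $nk^2$ conjugates of these short loops. Therefore
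\[ \delta_K(N)\ \leq\ nk^2\,\delta_K(CN/k)+C(k^2N)^D \]
for some constant $C$. Fix $k>C$ with $nk^2(C/k)^D\leq1/2$. Induction on $N$ then gives $\delta_K(N)\leq\Lambda N^D$, where $\Lambda=\max\{2Ck^{2D},\delta_K(k)\}$.
\end{proof}

\section{The slab lemma}\label{sec:slab}

In this section $K=K^n_m(r)$, with a fixed finite presentation on $\Xs$.

\subsection*{Straight words}
For a word $v$ in the basis of $F$ and $t\in[0,1]$, let $v[t]$ be the prefix of length $\lfloor t\abs{v}\rfloor$. Call $v$ \emph{straight} if $h(v[t])$ is within $3r$ of $t\,h(v)$ for all $t$. Powers of basis elements are straight.

For $q\in\Z^r$, follow the segment from $0$ to $q$, and record $a_i^{\pm1}$ each time the $i$th coordinate reaches a new integer, breaking ties arbitrarily. This gives a word $s(q)$ of height $q$ and length $\sum_i\abs{q_i}$. Both $s(q)$ and its inverse are straight. Define a retraction $\pi\colon F^n\to K$ by
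\[ \pi(g)=g\cdot s(-\phi(g))^{(n)}. \]

\begin{remark}\label{shadow}
On a set where $\phi$ is bounded, $\pi$ moves points a bounded distance. So by Lemma \ref{undistorted}, a sequence in $F^n$ with bounded steps and bounded $\phi$ is followed at bounded distance by an edge path in $K$ of comparable length. If the endpoints of the sequence lie in $K$, they are also the endpoints of the path.
\end{remark}

\begin{definition}
Let $V\subset\R^r$ be a linear subspace. A word in $\Xs$ \emph{lies in the $R$--slab of $V$} if, for every element $g$ represented by a prefix and every $\alpha$, the height $h(g_\alpha)$ is within $R$ of $V$.
\end{definition}

\begin{lemma}[Slab Lemma]\label{slab}
For each $R$ there is a constant $C$ with the following property. If $\dim V\leq n-2$, then every loop of length $\ell$ in the $R$--slab of $V$ has area at most $C\ell^2$.
\end{lemma}

\begin{proof}
In this proof, bounds may depend on $R$ but not on $V$. We may assume $\rho=\dim V\geq1$. Take a matrix whose columns are a basis of $V$, and renumber coordinates so that the first $\rho$ rows give a minor of largest absolute value. By Cramer's rule, $V=\{(x,Ax)\mid x\in\R^\rho\}$ for a matrix $A$ with entries in $[-1,1]$. Let $\pr\colon\Z^r\to\Z^\rho$ be the projection, and define $\tau\colon\Z^\rho\to\Z^r$ by $\tau(x)=(x,\lfloor Ax\rfloor)$. The words
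\[ s_{x,i}=s\bigl(\tau(x+e_i)-\tau(x)\bigr)\qquad(x\in\Z^\rho,\ i\leq\rho) \]
have bounded length.

Let $T$ be the largest subtree of the Cayley tree of $F$ which contains $1$ and whose vertices have heights within $R$ of $V$. For a vertex $g\in T$ put $\hat g=g\cdot s\bigl(\tau\pr h(g)-h(g)\bigr)$. This element has height $\tau\pr h(g)$ and is a bounded distance from $g$. Consider an edge of $T$ from $g$ to $gc$, where $c$ is a basis element, and let $x=\pr h(g)$. Define $u\in F$ by
\begin{equation}\label{edgeloop}
\widehat{gc}=\begin{cases}\hat g\,u\,s_{x,i}&\text{if $c=a_i$ with $i\leq\rho$,}\\ \hat g\,u&\text{otherwise.}\end{cases}
\end{equation}
Then $h(u)=0$, and $\abs{u}\leq R'$ for some $R'$ independent of $V$.

Let $F'$ be free on letters $a'_1,\dotsc,a'_\rho$ together with one letter $c_u$ for each $u\in F$ with $h(u)=0$ and $\abs{u}\leq R'$. Give it the height $h'(a'_i)=e_i$, $h'(c_u)=0$, and let $K'\leq(F')^n$ be the resulting kernel of type $(n,\rho)$. It has quadratic Dehn function by Theorem \ref{known}. Only finitely many groups $K'$ arise as $V$ varies.

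Since we are working with trees, we may define maps $f\colon F'\to F$ and $j\colon T\to F'$ edge by edge. Put $f(1)=1$ and
\[ f(ga'_i)=f(g)\,s_{h'(g),i},\qquad f(gc_u)=f(g)\,u. \]
Put $j(1)=1$, and let $j(gc)$ be $j(g)c_ua'_i$ or $j(g)c_u$ in the two cases of \eqref{edgeloop}. Both maps have bounded Lipschitz constant. Induction along the trees shows that
\[ hf=\tau h',\qquad h'j=\pr h,\qquad fj(g)=\hat g. \]

Now let $w$ be a loop of length $\ell$ in the $R$--slab of $V$. All coordinates of its vertices lie in $T$. Applying $j$ in each coordinate gives a closed sequence in $K'$ with bounded steps. By Lemma \ref{undistorted} it extends to a loop of length $O(\ell)$ in $K'$, and this loop bounds a van Kampen diagram of area $O(\ell^2)$.

Map the vertices of the diagram to $F^n$ by applying $f$ in each coordinate. If $\sum_\alpha x_\alpha=0$ then the entries of $\sum_\alpha\tau(x_\alpha)$ lie in $[-n,0]$, so $\phi$ is bounded on the image. After applying $\pi$, adjacent vertices of the diagram therefore go to points a bounded distance apart in $K$. Join these by geodesics. Each $2$--cell becomes a loop of bounded length, and so of bounded area. Since $fj(g)=\hat g$, the boundary of the diagram follows $w$ at bounded distance, and the annulus between them has area $O(\ell)$.
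\end{proof}

\subsection*{Projected loops}
Next we extend $\pi$ from points to syllables.

\begin{lemma}\label{projectededge}
Let $g\in F^n$ and let $y$ be a syllable. Put $p=\phi(g)$ and $q=\phi(y)$. There is a word $P(g,y)$ in $\Xs$, of length $O(\abs{p}+\abs{y}+1)$, which represents $\pi(g)^{-1}\pi(gy)$. Each coordinate of each of its prefixes has height within $O(1)$ of the set $\{\lambda p+\mu q\mid\abs{\lambda},\abs{\mu}\leq2\}$.
\end{lemma}

\begin{proof}
Write $y=v^{(\alpha)}$. If $\alpha=n$, the element in question is $u^{(n)}$ with $u=s(-p)^{-1}\,v\,s(-p-q)$. If $\alpha\neq n$, it is $v^{(\alpha)}(v^{-1})^{(n)}\cdot u^{(n)}$ with $u=v\,s(-p)^{-1}s(-p-q)$. In that case we begin by traversing $v^{(\alpha)}$ and $(v^{-1})^{(n)}$ simultaneously.

In both cases $u$ is a product $v_1v_2v_3$ of straight words with heights $p_1$, $p_2$, and $-p_1-p_2$, where $\{p_1,p_2\}=\{p,q\}$. We traverse $u^{(n)}$ while compensating in the first two factors. That is, the coordinates $1$, $2$, and $n$ run through the three stages
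\begin{gather*}
\bigl(s(-p_1)[t],\ 1,\ v_1[t]\bigr),\qquad
\bigl(s(-p_1),\ s(-p_2)[t],\ v_1\cdot v_2[t]\bigr),\\
\bigl(s(-p_1)[1-t],\ s(-p_2)[1-t],\ v_1v_2\cdot v_3[t]\bigr),
\end{gather*}
each for $t\in[0,1]$. This motion ends at $u^{(n)}$. By straightness, $\phi$ stays bounded and the heights are as claimed. Now apply Remark \ref{shadow}.
\end{proof}

The \emph{projection} of a sequence of syllables $y_1,\dotsc,y_l$ based at $g$ is the word $P(g,y_1)P(gy_1,y_2)\dotsm P(gy_1\dotsm y_{l-1},y_l)$. It is a loop if $y_1\dotsm y_l=1$.

\begin{remark}\label{cells}
Suppose $y_1\dotsm y_l=1$ with $l\leq4$, and that $\abs{\phi(g)}$ and all $\abs{y_i}$ are $O(N)$. Suppose also that each $\phi(y_i)$ is within distance $1$ of a subspace $W$ with $\dim W\leq n-3$. By Lemma \ref{projectededge}, the projection has length $O(N)$ and lies in an $O(1)$--slab of $W+\R\phi(g)$. By the Slab Lemma, its area is $O(N^2)$.
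\end{remark}

\begin{proposition}\label{polygons}
Let $w$ be a loop in $K$ of length at most $N$.
\begin{enumerate}
\item For every $n\geq3$, $\area(w)=O(N^4)$.
\item If $w$ consists of at most $k$ $\Xs$--syllables, then $\area(w)$ is $O(k^2N^3)$ for $n=4$ and $O(k^2N^2)$ for $n\geq5$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), regard each letter of $w$ as an $\Xs$--syllable and put $k=N$. In both parts, write each $\Xs$--syllable as a product of one or two syllables, and replace it by their projection. The two paths form a loop of length $O(N)$ in an $O(1)$--slab of a coordinate axis, so these replacements have total area $O(kN^2)$.

We now have the projection of a sequence of at most $2k$ syllables with product $1$. This sequence can be reduced to the empty one by $O(k^2)$ moves of three kinds: interchanging adjacent syllables from different factors, merging adjacent powers of the same basis element, and deleting a trivial syllable. In (1) we merge only inverse pairs, so that all sizes stay at most $1$. No move increases the total length, so $\abs{\phi}\leq2N$ at every vertex that occurs. Each move changes the projection by a projected loop with at most four syllables.

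In (1), Remark \ref{cells} applies to every move with $W=0$. The total area is $O(N^2\cdot N^2)$.

In (2) with $n\geq5$, the remark applies to every move, with $W$ spanned by at most two coordinate vectors. When $n=4$ we may take $W$ to be a coordinate axis. This covers merges and their inverses, deletions, and the interchange of a syllable with a single letter. To interchange two syllables, split one into letters, move the letters across one at a time, and merge them again. This takes $O(N)$ moves, each of area $O(N^2)$.
\end{proof}

\section{Lower bounds from nilpotent groups}\label{sec:lower}

\subsection*{Lipschitz lifts}
A map $f$ from a finitely generated group to a Lie group is \emph{Lipschitz} if $f(g)^{-1}f(g')$ stays in a compact set as $g,g'$ range over adjacent vertices. The next lemma is a form of Gersten's theorem that hyperbolic groups have no $\ell^\infty$--cohomology in degree two \cite{Gersten}.

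\begin{lemma}\label{lift}
Let $G$ be hyperbolic and let $L$ be a simply connected nilpotent Lie group. Every Lipschitz map $G\to L/[L,L]$ lifts to a Lipschitz map $G\to L$.
\end{lemma}

\begin{proof}
By induction, it is enough to lift a Lipschitz map $f\colon G\to L/Z$, where $Z\cong\R$ is central. Let $\tilde f$ be any lift. For each edge $e$ from $g$ to $g'$, choose a lift $\lambda(e)$ of $f(g)^{-1}f(g')$ in a fixed compact set, so that reversing $e$ inverts $\lambda(e)$. Define $c(e)\in Z$ by $\tilde f(g)\lambda(e)=\tilde f(g')c(e)$.

The sum of $c$ around a loop equals the product of the elements $\lambda(e)$, so it is bounded on relator loops. The linear isoperimetric inequality gives a constant $C$ with $\abs{c(w)}\leq C\abs{w}$ for every closed path $w$. Hence
\[ b(g)=\inf\{\,c(p)+C\abs{p}\mid p\text{ is an edge path from $1$ to $g$}\,\} \]
is finite, and $\abs{b(g')-b(g)-c(e)}\leq C$ for every edge. The lift $g\mapsto\tilde f(g)b(g)$ is therefore Lipschitz.
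\end{proof}

\subsection*{Two closed forms}
For $n=3$ and $n=4$ we specify a graded simply connected nilpotent Lie group $L$, with abelianization $\R^{n-1}$, by giving a basis of left-invariant $1$--forms. Let $H$ be the kernel of the sum map $L^n\to\R^{n-1}$. A subscript on a form indicates the factor of $L^n$, and products are wedge products.

For $n=3$, take forms $\xi,\eta,\zeta,\mu,\nu$ of weights $1,1,2,3,3$, with
\[ d\xi=d\eta=0,\qquad d\zeta=\xi\eta,\qquad d\mu=\xi\zeta,\qquad d\nu=\eta\zeta. \]
Reading subscripts modulo $3$, put
\[ \Omega=\sum_\alpha\Bigl(2\zeta_\alpha\zeta_{\alpha+1}+\mu_\alpha(\eta_{\alpha+1}-\eta_{\alpha-1})-\nu_\alpha(\xi_{\alpha+1}-\xi_{\alpha-1})\Bigr). \]
Then $d\Omega$ is the sum of the three cyclic permutations of
\[ \zeta_1\bigl(2\xi_3\eta_3-2\xi_2\eta_2-\xi_1(\eta_2-\eta_3)+\eta_1(\xi_2-\xi_3)\bigr). \]
On $H$ we have $\xi_1=-\xi_2-\xi_3$ and $\eta_1=-\eta_2-\eta_3$, and this expression vanishes. Thus $\Omega$ is closed on $H$. It has weight $4$.

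For $n=4$, take closed forms $\xi^1,\xi^2,\xi^3$ of weight $1$ and forms $\zeta^1,\zeta^2,\zeta^3$ of weight $2$, with $d\zeta^i=\xi^{i+1}\xi^{i+2}$ (superscripts modulo $3$). Define symmetric coefficients by $c_{12}=c_{34}=1$, $c_{13}=c_{24}=-1$, and $c_{14}=c_{23}=0$, and put
\[ \Omega=\sum_{\alpha\neq\beta}c_{\alpha\beta}\sum_i\zeta^i_\alpha\xi^i_\beta. \]
The $3$--form $D_{\alpha\beta\gamma}=\sum_{\omega\in S_3}\sgn(\omega)\,\xi_\alpha^{\omega(1)}\xi_\beta^{\omega(2)}\xi_\gamma^{\omega(3)}$ is symmetric in its subscripts, and $2\,d\Omega=\sum_{\alpha\neq\beta}c_{\alpha\beta}D_{\alpha\alpha\beta}$. On $H$ we have $\sum_\gamma D_{\alpha\beta\gamma}=0$, and so
\[ 0=\sum_{\alpha<\beta}c_{\alpha\beta}\sum_\gamma D_{\alpha\beta\gamma}
=2\,d\Omega+\sum_{\alpha<\beta<\gamma}(c_{\alpha\beta}+c_{\beta\gamma}+c_{\alpha\gamma})D_{\alpha\beta\gamma}. \]
Each coefficient in the last sum is zero. Thus $\Omega$ is again closed on $H$. It has weight $3$.

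\begin{proposition}\label{lower}
Let $K$ be a kernel of type $(n,r)$ with hyperbolic factors, where $n\in\{3,4\}$ and $r\geq n-1$. Then $N^{7-n}\preceq\delta_K(N)$.
\end{proposition}

\begin{proof}
Compose the height on $G_\alpha$ with projection to the first $n-1$ coordinates, and lift the result to a Lipschitz map $G_\alpha\to L$ taking $1$ to $1$. The product of these lifts restricts to a Lipschitz map $f\colon K\to H$. Extend $f$ over the edges of the Cayley graph, using left translates of one-parameter subgroups.

The group $H$ is contractible, so $\Omega$ has a primitive. For a closed curve $\gamma$ in $H$ let $I(\gamma)$ be the integral of this primitive. It equals the integral of $\Omega$ over any disk bounded by $\gamma$, so it is invariant under left translation. In particular $I$ is bounded on the images of relator loops, and
\begin{equation}\label{stokes}
\abs{I(f(w))}\leq C\area(w)
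\end{equation}
for every loop $w$ in $K$.

Let $p=[x_1^{12},x_2^{13}]$, which represents $[a_1,a_2]^{(1)}$. Let $q=[x_1^{21},x_2^{23}]$ if $n=3$, and $q=x_3^{23}$ if $n=4$. The first coordinate of $q$ is trivial, so $w_1=[p,q]$ is a loop. The same is true of the word $w_N$ obtained by replacing each letter of $w_1$ with its $N$th power.

Let $E_i$ be the weight one elements of the dual basis of the Lie algebra of $L$. Reading each $x_i^{\alpha\beta}$ as the path $\exp t(E_i^{(\alpha)}-E_i^{(\beta)})$, $t\in[0,1]$, turns $w_1$ into a closed curve $\gamma$ in $H$. It is the commutator of two paths whose endpoints $\bar p$ and $\bar q$ commute. Changing one of these paths, with the same endpoint, adds two translates of a closed curve with opposite orientations, and so does not change $I$. We may therefore use one-parameter subgroups, which gives $I(\gamma)=\pm\Omega(\log\bar p,\log\bar q)$.

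When $n=3$, all weight one forms vanish on $\log\bar p$ and $\log\bar q$. Only the term $2\zeta_1\zeta_2$ contributes, and $I(\gamma)=\pm2$. When $n=4$, we have $\log\bar p=[E_1,E_2]^{(1)}$ and $\log\bar q=E_3^{(2)}-E_3^{(3)}$, so $I(\gamma)=\pm(c_{12}-c_{13})=\pm2$.

Finally, let $\gamma_N$ be the image of $f(w_N)$ under the dilation of $H$ by $1/N$, traversed at $N$ edges per unit time. The left logarithmic derivative of $f(w_N)$ is bounded on each edge, and its weight one part is $\pm(E_i^{(\alpha)}-E_i^{(\beta)})$ for the corresponding letter. Rescaling multiplies the weight $j$ part by $N^{1-j}$. So the logarithmic derivative of $\gamma_N$ converges uniformly to that of $\gamma$. Hence $\gamma_N\to\gamma$ uniformly, together with derivatives, and $I(\gamma_N)\to\pm2$. Since $\Omega$ has weight $7-n$, we have $I(f(w_N))=N^{7-n}I(\gamma_N)$. The loop $w_N$ has length $O(N)$, so the result follows from \eqref{stokes}.
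\end{proof}

\section{Filling disks in kernels}\label{sec:disks}

We can now state the main theorem and derive its corollaries.

\begin{theorem}\label{mainthm}
Let $K$ be a kernel of type $(n,r)$ with hyperbolic factors.
\begin{enumerate}
\item If $n=3$ and $r\geq2$ then $\delta_K(N)\simeq N^4$.
\item If $n=4$ and $r\geq3$ then $\delta_K(N)\simeq N^3$.
\item In all other cases, $N^2\preceq\delta_K(N)\preceq N^{2+\epsilon}$ for every $\epsilon>0$.
\end{enumerate}
The upper bounds hold whenever the factors are combable.
\end{theorem}

\begin{corollary}\label{freecor}
Let $S$ be a subgroup of a product of $n\geq3$ free groups.
\begin{enumerate}
\item If $n=3$ and $S$ is finitely presented, then $\delta_S$ is linear, quadratic, or quartic.
\item If $n=4$ and $S$ is of type $\Fs_3$, then $\delta_S$ is linear, quadratic, or cubic.
\item If $S$ is of type $\Fs_l$ with $l\geq 2n/3$, then $\delta_S(N)\preceq N^4$.
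\end{enumerate}
\end{corollary}

\begin{proof}
The reduction to kernels is well known; compare \cite{Kuckuck,ABILM1}. Suppose first that $S\leq G_1\times\dotsm\times G_n$ is a subgroup of any product of $n\geq3$ finitely generated groups, and that it projects to a finite index subgroup of every product of $n-1$ factors. For $\beta\neq\alpha$, the projection of $S\cap(G_\alpha\times G_\beta)$ has finite index in $G_\alpha$. Let $G'_\alpha$ be the intersection of these projections over $\beta$. Taking commutators for two different values of $\beta$ shows that $[G'_\alpha,G'_\alpha]\leq S$. So $S\cap\prod G'_\alpha$ is normal in $\prod G'_\alpha$ with abelian quotient, and each $G'_\alpha$ has finite index image in the quotient. Pass to the preimages of a finite index subgroup $\Z^r$ contained in all these images. We find that $S$ either has finite index, or is virtually a kernel of type $(n,r)$ whose factors have finite index in the groups $G_\alpha$.

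Now let $S$ be as in the corollary, of type $\Fs_l$, where $l=n-1$ in (1) and (2). Replace each free factor by the projection of $S$. A factor meeting $S$ trivially can be discarded, and a cyclic factor meeting $S$ nontrivially splits off from a finite index subgroup. Repeating these steps, we see that $S$ is virtually $\Z^j\times S'$. Here $S'$ is of type $\Fs_l$ and lies in a product of $n'\leq n-j$ nonabelian free groups of finite rank, mapping onto each factor and meeting each nontrivially. By a theorem of Kochloukova \cite{Kochloukova}, such a subgroup projects with finite index to every product of at most $l$ factors.

If $n'\leq l$ then $S$ is virtually a product of free groups, and $\delta_S$ is linear or quadratic. Otherwise, in (1) and (2) we have $n'=n$ and $j=0$. The first paragraph applies, and we conclude by Theorems \ref{mainthm} and \ref{known}. In (3) we have $3(n'-l)\leq n'$, so the factors can be divided into three blocks, each with at least $n'-l$ members. Then $S'$ projects with finite index to every pair of blocks. So $S'$ has finite index or is virtually a kernel of type $(3,r)$ with combable factors, and the quartic bound follows from Theorem \ref{mainthm}.
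\end{proof}

\begin{corollary}\label{kahlercor}
There is a smooth complex projective surface whose fundamental group has Dehn function $\simeq N^4$.
\end{corollary}

\begin{proof}
Let $C_1,C_2,C_3$ be double covers of an elliptic curve $E$, each branched over a nonempty set. They have genus at least two, and each $\pi_1(C_\alpha)$ maps onto $\pi_1(E)=\Z^2$. Adding the three covering maps gives a map $C_1\times C_2\times C_3\to E$. Dimca, Papadima, and Suciu \cite{DPS} showed that its generic fiber is a smooth projective surface whose fundamental group is the kernel of the induced homomorphism. This is a kernel of type $(3,2)$ with hyperbolic factors.
\end{proof}

\subsection*{Paths at a given scale}
From here until the proof of the theorem, $K=K^n_m(r)$ with $n\geq4$, and $\delta=\delta_K$. Put $d=3$ if $n=4$ and $d=2$ if $n\geq5$. Fix positive integers $k$ and $M$, and let $\sigma=\lceil M/k\rceil$.

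Implied constants will be independent of both $k$ and $M$, while $C_k$ denotes a constant that may depend on $k$ but not on $M$. In each lemma below, the constants in the conclusion depend on those in the hypotheses. For words $w,w'$ representing the same element, we write $w\approx w'$ if
\[ \area(w^{-1}w')\ \leq\ O(k^2)\,\delta(O(\sigma))+C_kM^d. \]
We will only ever combine a bounded number of such relations.

For $g$ in $F$ or $F^n$, let $\norm{g}$ be the least number of syllables of size at most $\sigma$ whose product is $g$.

\begin{definition}
An \emph{$\alpha$--step} is a word in $\Xs$ of length $O(\sigma)$ representing an element $g$ with $\norm{g_\beta}=O(1)$ for all $\beta\neq\alpha$. An \emph{$\alpha$--path} is a concatenation of $O(k)$ $\alpha$--steps. A \emph{polygonal path} is a concatenation of $O(k)$ $\Xs$--syllables of size at most $\sigma$.
\end{definition}

A polygonal path is an $\alpha$--path for every $\alpha$. By Proposition \ref{polygons}(2), a polygonal loop has area at most $C_kM^d$. By Lemma \ref{undistorted}, every $g\in K$ with $\norm{g}=O(k)$ is represented by a polygonal path $\poly{g}$. Since $n\geq4$, this path can be chosen to avoid factor $\alpha$ if $g_\alpha=1$.

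For $q\in\Z^r$ write $a^q=a_1^{q_1}\dotsm a_r^{q_r}$. Let $\alpha\neq\beta$. For $u\in F$ with $\abs{u}\leq\sigma$, let $\theta_{\alpha\beta}(u)$ be a shortest word for $u^{(\alpha)}(a^{-h(u)})^{(\beta)}$. This is an $\alpha$--step. For general $u$, cut the reduced word into blocks $u_1,\dotsc,u_l$, all of length $\sigma$ except that the last may be shorter, and put
\[ \Theta_{\alpha\beta}(u)=\theta_{\alpha\beta}(u_1)\dotsm\theta_{\alpha\beta}(u_l). \]
If $\abs{u}=O(k\sigma)$, this is an $\alpha$--path representing $u^{(\alpha)}\bar u^{(\beta)}$ for some $\bar u$ with $\norm{\bar u}=O(k)$. If also $h(u)=0$, then $u^{(\alpha)}$ is represented by the $\alpha$--path
\begin{equation}\label{standardpath}
\Theta_{\alpha\beta}(u)\,\bigl\langle(\bar u^{-1})^{(\beta)}\bigr\rangle.
\end{equation}

\begin{lemma}\label{onefactor}
Any two $\alpha$--paths representing the same element are related by $\approx$.
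\end{lemma}

\begin{proof}
It is enough to show that a loop $y_1\dotsm y_l$ made of $l=O(k)$ $\alpha$--steps satisfies $y_1\dotsm y_l\approx1$. Let $v_i$ be the $\alpha$--coordinate of $y_1\dotsm y_i$, so that $v_0=v_l=1$. Fix $\beta\neq\alpha$, and let $y'_i$ be the free reduction of $\Theta_{\alpha\beta}(v_{i-1})^{-1}\Theta_{\alpha\beta}(v_i)$. The points $v_{i-1}$ and $v_i$ are at distance $O(\sigma)$ in a tree, so they share all but $O(1)$ of their blocks. Hence $y'_i$ is an $\alpha$--step with the same $\alpha$--coordinate as $y_i$. Moreover $y'_1\dotsm y'_l$ is freely trivial.

Let $g_i\in K$ be the element $(y'_1\dotsm y'_i)^{-1}y_1\dotsm y_i$. Its $\alpha$--coordinate is trivial and $\norm{g_i}=O(k)$. Choose polygonal paths $\poly{g_i}$ avoiding factor $\alpha$, with $\poly{g_0}$ and $\poly{g_l}$ empty. These paths divide our loop into the $l$ loops
\begin{equation}\label{rung}
(y'_i)^{-1}\poly{g_{i-1}}\,y_i\,\poly{g_i}^{-1}.
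\end{equation}
If $z_1,\dotsc,z_t$ are the $\Xs$--syllables of $\poly{g_{i-1}}$, then \eqref{rung} is freely equal to
\[ \bigl((y'_i)^{-1}y_i\bigr)\bigl(y_i^{-1}z_1y_i\bigr)\dotsm\bigl(y_i^{-1}z_ty_i\bigr)\,\poly{g_i}^{-1}. \]
Each of the first $t+1$ terms has length $O(\sigma)$. It represents an element $g$ with $g_\alpha=1$, and hence with $\norm{g}=O(1)$. So at a cost of $\delta(O(\sigma))$ it can be replaced by $O(1)$ $\Xs$--syllables of size at most $\sigma$. What remains is a polygonal loop. Thus \eqref{rung} has area at most $O(k)\,\delta(O(\sigma))+C_kM^d$. Summing over $i$ proves the lemma.
\end{proof}

\begin{lemma}\label{twofactors}
Let $\alpha\neq\alpha'$. Let $U$ be an $\alpha$--path representing an element of factor $\alpha$, and $U'$ an $\alpha'$--path representing an element of factor $\alpha'$. Then $UU'\approx U'U$.
\end{lemma}

\begin{proof}
Choose $\beta,\beta'$ so that $\alpha,\beta,\alpha',\beta'$ are distinct. By Lemma \ref{onefactor} and \eqref{standardpath}, we may assume that $U=\Theta_{\alpha\beta}(u)\,Y$ and $U'=\Theta_{\alpha'\beta'}(u')\,Y'$. Here $Y$ and $Y'$ are polygonal paths representing elements of the factors $\beta$ and $\beta'$.

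Each step of $\Theta_{\alpha\beta}(u)$ commutes in $K$ with each step of $\Theta_{\alpha'\beta'}(u')$. So these two paths can be interchanged using $O(k^2)$ loops of length $O(\sigma)$. The commutators $[\Theta_{\alpha\beta}(u),Y']$ and $[Y,Y']$ are closed $\alpha$--paths, and $[Y,\Theta_{\alpha'\beta'}(u')]$ is a closed $\alpha'$--path. Lemma \ref{onefactor} applies to all three.
\end{proof}

\subsection*{Spanning triangles}
Let $g\in K$ have word length at most $M$. Write
\[ g=u_1^{(1)}\dotsm u_n^{(n)}\,\check g,\qquad\text{where}\quad\check g=\bigl(a^{h(g_1)},\dotsc,a^{h(g_n)}\bigr)\in K. \]
Each $u_\alpha$ has height zero and length at most $2M$, and $\norm{\check g}=O(k)$. A \emph{spanning path at scale $M$} for $g$ is a word $U_1\dotsm U_nZ$, where $U_\alpha$ is an $\alpha$--path representing $u_\alpha^{(\alpha)}$ and $Z$ is a polygonal path representing $\check g$. Such paths exist by \eqref{standardpath}, and we fix the implied constants in this definition once and for all. With $k$ fixed, a spanning path at one scale is also a spanning path at every larger scale.

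\begin{lemma}\label{triangle}
If $S$, $S'$, and $S''$ are spanning paths at scale $M$ for $g$, $g'$, and $gg'$, then $SS'\approx S''$.
\end{lemma}

\begin{proof}
Use primes to distinguish the pieces of the three paths. Each coordinate of $ZZ'(Z'')^{-1}$ has height zero. So there are polygonal paths $Y_\alpha$, each representing an element of factor $\alpha$, such that $ZZ'\approx Y_1\dotsm Y_nZ''$. Hence
\[ SS'\ \approx\ \prod_\alpha U_\alpha\cdot\prod_\alpha\bigl(ZU'_\alpha Z^{-1}\bigr)\cdot\prod_\alpha Y_\alpha\cdot Z''. \]
Each of $U_\alpha$, $ZU'_\alpha Z^{-1}$, and $Y_\alpha$ is an $\alpha$--path representing an element of factor $\alpha$. Sort these $3n$ paths by factor, using Lemma \ref{twofactors}. The three belonging to factor $\alpha$ then form an $\alpha$--path representing the same element as $U''_\alpha$. By Lemma \ref{onefactor} it can be replaced by $U''_\alpha$.
\end{proof}

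\begin{proof}[Proof of Theorem \textup{\ref{mainthm}}]
The lower bounds in (1) and (2) are Proposition \ref{lower}. In every case $x_1^{12}$ and $x_1^{13}$ generate a copy of $\Z^2$ in $K$. So $K$ is not hyperbolic, which gives the lower bound in (3).

For the upper bounds, Lemma \ref{transfer} lets us assume that $K=K^n_m(r)$. Theorem \ref{known} covers $r\leq n-2$, and Proposition \ref{polygons}(1) covers $n=3$. It remains to show that if $n\geq4$, then $\delta(N)\preceq N^D$ for every $D$ with $D\geq d$ and $D>2$.

Let $w$ be a loop of length at most $N$, where $2^{j-1}<N\leq2^j$ and $j\geq1$. Pad it with pauses to length $2^j$ and bisect it repeatedly. For each of the resulting subwords of length $2^i$, choose a spanning path at scale $2^i$, using the empty path for $w$ itself. These paths divide $w$ into $2^j$ bigons of length $O(k)$, together with $2^{j-i}$ triangles at scale $2^i$ for each $i=1,\dotsc,j$. By Lemma \ref{triangle} there is a constant $C$, independent of $k$ and $N$, such that
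\[ \delta(N)\ \leq\ C_kN+\sum_{i=1}^{j}2^{j-i}\Bigl(Ck^2\,\delta\bigl(C\lceil2^i/k\rceil\bigr)+C_k2^{id}\Bigr). \]

Let $k\geq4C$, and suppose inductively that $\delta(N')\leq\Lambda(N')^D$ for all $N'<N$. The terms with $2^i<k$ contribute at most $C_kN$, after enlarging $C_k$. For the others, $C\lceil2^i/k\rceil\leq2C\cdot2^i/k<N$, so the inductive hypothesis applies. Since $\sum_{i=1}^j2^{j-i}2^{iD}\leq2(2N)^D$, we obtain
\[ \delta(N)\ \leq\ \Bigl(2C(4C)^Dk^{2-D}\Lambda+C'_k\Bigr)N^D, \]
where $C'_k$ is independent of $N$ and $\Lambda$. Because $D>2$, we can fix $k$ so large that $2C(4C)^Dk^{2-D}\leq1/2$. With $\Lambda=\max\{2C'_k,\delta(1)\}$, the induction gives $\delta(N)\leq\Lambda N^D$ for all $N$.
\end{proof}

\end{document}
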